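# Infinite minimal surfaces in a random cubic lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We put independent nonnegative weights on the $k$-cells of $\mathbb Z^{k+n}$ and study the mod 2 surface of least weight with a flat boundary. For every $k\ge3$ and every codimension $n$, we prove that this surface is localized and converges to an infinite minimal surface, provided that a variance parameter of the weights is at most $c_nk/\log k$. The weights may vanish, have atoms or be unbounded. In particular, for every coupling law with an exponential moment, the disordered Ising ferromagnet has non-constant ground states in all sufficiently large dimensions.

## 1. Introduction

A cutset of $\mathbb Z^D$ can be drawn in the dual lattice as a hypersurface. The minimal cutset for random capacities is then a least-weight surface, which is the starting point of Kesten's higher-dimensional first-passage percolation [10]. The same minimization makes sense for surfaces of any dimension $k<D$. A basic question is whether there are infinite surfaces that no finite modification can improve.

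For $k=1$ this is the problem of bigeodesics. For $k=D-1$ it is the long-standing question of whether the disordered ferromagnet has non-constant ground states [13]. In the plane the two problems coincide, and a negative answer for atomless weights, under a moment assumption, appears in the preprint [14].

A positive answer was obtained by Bassan, Gilboa and Peled [2] for hypersurfaces in dimension $D\ge4$, after the work of Bovier and Külske [4] on a solid-on-solid approximation. It requires atomless weights that are bounded away from zero and sufficiently concentrated. Thus it does not apply, in any dimension, to the uniform law on $[0,1]$, the exponential law or Bernoulli dilution. In higher codimension, Dembin, Elboim, Hadas and Peled [6] treat graphs of functions $\mathbb Z^k\to\mathbb R^n$ with a quadratic elastic energy. We know of no corresponding localization result for lattice surfaces.

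In this article we construct infinite minimal surfaces of every dimension $k\ge3$ and every codimension. The disorder must be weak when $k$ is small, but any fixed law with an exponential moment is allowed once $k$ is large.

## 2. Notation and results

### Surfaces

Let $D=k+n$ with $k\ge3$ and $n\ge1$. A cell of the cubic lattice $\mathbb Z^D$ is a product $\sigma\times\rho$ of a cell of $\mathbb Z^k$ and a cell of $\mathbb Z^n$. The $k$-cells are called *plaquettes*, and the points of $\mathbb Z^k$ are called *sites*.

The *shadow* of $\sigma\times\rho$, or of $\sigma$, is the set of sites $x$ with $\sigma\subset x+[0,1]^k$. If $\dim\sigma=k-j$, it is a discrete cube of $2^j$ sites. A plaquette is said to lie *over* each site of its shadow. The *foot* $f(q)$ of $q=\sigma\times\rho$ is the lowest vertex of $\sigma$, and it belongs to the shadow. The plaquettes $(x+[0,1]^k)\times\{z\}$ are called *horizontal* and are written $(x,z)$.

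A *surface* is a set of plaquettes such that each $(k-1)$-cell is a face of an even number of them. An example is the plane $\Pi=\{(x,0):x\in\mathbb Z^k\}$.

The plaquettes carry independent copies $t_q$ of a variable $t\ge0$, and we write $t(F)=\sum_{q\in F}t_q$. We normalize $\mathbb Et=1$ and assume that, for some $v>0$,
$$
\mathbb E\,e^{\lambda(t-1)}\le e^{v\lambda^2}\qquad\text{for }|\lambda|\le 1/v. \tag{1}
$$
Every law with an exponential moment satisfies (1) for some $v$. A surface $S$ is *minimal* if $t(Z\cap S)\le t(Z\setminus S)$ for every finite surface $Z$.

A *domain* is a finite set $\Lambda\subset\mathbb Z^k$ with connected complement. Let $\mathcal S_\Lambda$ be the set of surfaces $S$ such that $S\triangle\Pi$ is finite and consists of plaquettes whose shadow meets $\Lambda$. The *energy* $H(S)$ is the total weight of the plaquettes of $S$ whose shadow meets $\Lambda$.

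Since ties are possible, we order $\mathcal S_\Lambda$ as follows. Of two surfaces we prefer the one of smaller energy, then the one containing fewer plaquettes of their symmetric difference, then the one not containing the first plaquette of this difference, for the lexicographic order of the centres. This order is total, and the comparison of $S$ and $S'$ depends only on $(S\setminus S',S'\setminus S)$. The best element, when there is one, is denoted by $S_\Lambda$.

### Links with the disordered ferromagnet

Let $n=1$. Put spins $\pm1$ at the centres of the unit cubes of $\mathbb Z^D$, and let $t_q$ be the coupling of the two spins separated by $q$. Surfaces are exactly the interfaces of spin configurations, and minimal surfaces correspond to ground states. The surface $S_\Lambda$ is the minimal cutset produced by Dobrushin boundary conditions on $\Lambda\times\mathbb Z$.

Theorem 1.2 of [2] gives non-constant ground states for $D\ge4$ when the coupling law $\nu$ is atomless, $\min\operatorname{supp}\nu>0$ and
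$$
\frac{w}{\min\operatorname{supp}\nu}\le c\,\frac{\sqrt D}{\log D}. \tag{2}
$$
Here $w$ is the diameter of the support of $\nu$, or the Lipschitz constant of a map sending the standard Gaussian law to $\nu$.

### Main results

**Theorem 2.1.** *For each $n\ge1$ there is $c_n>0$ with the following property. Let $k\ge3$, put $\alpha=(k-2)/(k-1)$, and suppose that (1) holds with*
$$
v\le c_n\,\frac{k}{\log k}. \tag{3}
$$
*Then $S_\Lambda$ exists almost surely for each domain $\Lambda$, and there are $C_1,C_2>0$, depending only on $k$ and $n$, such that the following hold.*

1. *For all $\Lambda$, $x$ and $h\ge0$, the probability that $S_\Lambda$ has a plaquette over $x$ at distance at least $h$ from $\Pi$ is at most $C_1e^{-C_2h^\alpha}$.*
2. *If the domains $\Lambda,\Lambda'$ contain $x+[-L,L]^k$, the probability that $S_\Lambda$ and $S_{\Lambda'}$ differ over $x$ is at most $C_1e^{-C_2L^\alpha}$.*
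3. *Almost surely, $S_{[-L,L]^k}$ is eventually constant over each site as $L\to\infty$. The limit $S_\infty$ is a minimal surface. Over each site it has finitely many plaquettes, an odd number of which are horizontal. It is covariant under translations of the weights by $\mathbb Z^k\times\{0\}$. Moreover, there are infinitely many distinct minimal surfaces with these properties.*

Theorem 2.1 has the following consequences.

**Corollary 2.2.** *Let $\nu\ne\delta_0$ be a law on $[0,\infty)$ with an exponential moment. There is $D_0(\nu)$ such that, for $D\ge D_0(\nu)$, the ferromagnet on $\mathbb Z^D$ with independent couplings of law $\nu$ almost surely has infinitely many non-constant ground states. In every vertical column, their spins are eventually $+1$ upwards and eventually $-1$ downwards.*

**Corollary 2.3.** *There are a constant $C$ and numbers $p_D<1$, $D\ge4$, such that the conclusions of Theorem 2.1 hold for the minimal cutsets of Bernoulli bond percolation on $\mathbb Z^D$ whenever $p\ge\min(p_D,\,C\log D/D)$.*

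In high dimension, this range comes within a logarithmic factor of the percolation threshold, which is of order $1/D$.

**Corollary 2.4.** *Let $D\ge5$. Ising lattice gauge theory on $\mathbb Z^D$, with independent couplings satisfying (1) and (3) for $k=D-2$ and $n=2$, almost surely has ground states with infinitely many frustrated squares.*

For the laws in (2), with mean $m$, condition (1) holds after normalization with $v=w^2/(2m^2)$. It is therefore enough that $w/m\le c\sqrt{D/\log D}$. So we also recover the existence result under (2), up to the value of the constant, with the mean in place of the minimum and a better dependence on $D$. We do not treat the anisotropic model of [2].

Several ingredients of the proof come from earlier work. Walls go back to Dobrushin [8]. Comparing ground energies in transformed environments is the idea of Ding and Zhuang [7], and chaining over coarse-grainings is due to Fisher, Fröhlich and Spencer [9]. Their adaptation to interfaces, through vertical shifts of the weights and energies restricted by bounds on the number of layers, is due to [2].

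We add three things: a wall decomposition valid in any codimension, a count of walls whose entropy per plaquette tends to $0$ as $k\to\infty$, and a rule for enlarging a set of walls that preserves this count. The small entropy replaces the lower bound on the weights.

Section 3 contains a concentration inequality and the combinatorics of walls. In Section 4 we choose a set of walls to erase, and in Section 5 we show that erasing a large set lowers the energy. The results above are deduced in Section 6. Section 7 describes what remains open.

## 3. Preliminary results

**Notation.** We put $\kappa=(\log k)/k\ge1/k$. The letters $c,C$ denote positive constants that depend only on $n$ and may change from line to line. Connectivity in $\mathbb Z^k$ always refers to nearest neighbours. Vectors of $\mathbb Z^n$ act on plaquettes by translation.

### 3.1. Concentration

**Lemma 3.1.** *Let $X=\inf_i(m_i+t(F_i))$, where the family is countable and nonempty, the $m_i\ge0$ are constants, and $|F_i|\le M$. If $X'$ has the same law as $X$, then*
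$$
\mathbb P(X-X'\ge y)\le2\exp\Big(-\frac{cy^2}{(1+v)M}\Big)\qquad\text{for }0\le y\le M .
$$

*Proof.* We use the entropy method [3, Chapter 6]. Put $b=1+v$. By (1), $\mathbb E\cosh((t-1)/b)\le1+2/b$. Since $u^2e^{|u|/2}\le C(\cosh u-1)$, it follows that $\mathbb E[t^2e^{t/(2b)}]\le Cb$.

Suppose first that the family is finite, and let $F_*$ be the first optimal set. Let $X^q$ be the value of $X$ when $t_q$ is replaced by an independent copy $t'_q$. Then $\Delta_q=(X^q-X)_+\le t'_q\mathbf 1_{q\in F_*}$.

Apply the subadditivity of entropy, and in each coordinate the bound $\operatorname{Ent}(e^{Y})\le\operatorname{Cov}(Y,e^{Y})$. For $|\lambda|\le1/(2b)$ this gives
$$
\operatorname{Ent}(e^{\lambda X})\le\sum_q\mathbb E\big[\lambda\Delta_q(e^{\lambda\Delta_q}-1)e^{\lambda X}\big]\le CbM\lambda^2\,\mathbb Ee^{\lambda X}.
$$
Herbst's argument yields $\mathbb Ee^{\lambda(X-\mathbb EX)}\le e^{CbM\lambda^2}$ in the same range. This extends to countable families by dominated convergence. Chernoff's bound for the upper tail of $X$ and the lower tail of $X'$ ends the proof. ∎

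### 3.2. Walls

Fix $S\in\mathcal S_\Lambda$ and let $\mu_x=\{z:(x,z)\in S\}$. If the cubes of two neighbours $x,y$ have common face $\sigma$, let $\gamma_{xy}$ be the set of edges $\rho$ of $\mathbb Z^n$ with $\sigma\times\rho\in S$. Since $S$ is a surface,
$$
\text{the mod 2 boundary of }\gamma_{xy}\text{ is }\mu_x\triangle\mu_y. \tag{4}
$$
Hence $|\mu_x|$ has constant parity, and so it is always odd.

A site is *good* if exactly one plaquette of $S$ lies over it, and *bad* otherwise. If $y$ is good and $x$ is a neighbour of $y$, then $\gamma_{xy}=\varnothing$ and $\mu_x=\mu_y$ is a singleton.

A *wall* is a connected component $W$ of the finite set of bad sites. A shadow of a plaquette of $S$ that meets $W$ is contained in $W$. Let $S[W]$ be the set of these plaquettes, and define the *size* of $W$ by
$$
s(W)=|S[W]|-|W|.
$$
This is the number of non-horizontal plaquettes in $S[W]$ plus $\sum_{x\in W}(|\mu_x|-1)$. In particular $|W|\le2^ns(W)$.

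We shall repeatedly use the following observation.

**(O)** *If $\dim\sigma\le k-2$, all plaquettes of $S$ having a $(k-1)$-face of the form $\sigma\times\rho$ lie over a single wall.*

Indeed, they are not horizontal, and the shadow of each is the shadow of $\sigma$ or a half of it. Any two such sets intersect or are adjacent.

We next give a height to every site, including those covered by several sheets. For $1\le i\le n$ and $m\in\mathbb Z$, let $\epsilon_x^i(m)\in\{0,1\}$ be the parity of $|\{z\in\mu_x:z_i\le m\}|$, and put
$$
a_i(x)=\sum_{m\in\mathbb Z}\big(\mathbf 1_{m\ge0}-\epsilon^i_x(m)\big).
$$
If $\mu_x=\{z\}$, then $a(x)=z$. Translating $\mu_x$ translates $a(x)$ by the same vector. By (4), $\epsilon^i_x(m)\ne\epsilon^i_y(m)$ only if an edge of $\gamma_{xy}$ joins the levels $m$ and $m+1$ of the $i$th coordinate. Thus
$$
\|a(x)-a(y)\|_1\le|\gamma_{xy}|.
$$

In a unit square of $\mathbb Z^k$, all the edges along which $a$ changes lie in the same wall. So if we keep the increments of $a$ on the edges inside a wall $W$ and set the others to zero, the sum around each square still vanishes. These are therefore the increments of a unique finitely supported function $\tau_W:\mathbb Z^k\to\mathbb Z^n$. It vanishes on the infinite component of $\mathbb Z^k\setminus W$, and
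$$
a=\sum_W\tau_W,\qquad \sum_{\{x,y\}:\,x\sim y}\|\tau_W(x)-\tau_W(y)\|_1\le s(W). \tag{5}
$$

**Lemma 3.2 (Erasing walls).** *Let $V$ be a union of walls, let $S[V]$ be the set of plaquettes of $S$ over $V$, and put $\tau=\sum_{W\subset V}\tau_W$. Then*
$$
\widehat S=\{q-\tau(f(q)):q\in S\setminus S[V]\}\cup\{(x,a(x)-\tau(x)):x\in V\}
$$
*belongs to $\mathcal S_\Lambda$. Its walls are the remaining walls of $S$, and its height function is $a-\tau$.*

*Proof.* We check the parity condition at the $(k-1)$-cells $\sigma\times\rho$ for a fixed $\sigma$. The function $\tau$ is constant on each wall outside $V$. If $\dim\sigma\le k-2$, it follows from (O) that the plaquettes concerned are either all deleted or all translated by one vector.

Now let $\sigma$ be the face between $x$ and $y$.

- If $x,y\notin V$, then $\tau(x)=\tau(y)$, and again all the plaquettes concerned are translated by one vector.
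- If $x,y\in V$, only two horizontal plaquettes remain, and they have the same height.
- If $x\in V$ and $y\notin V$, then $y$ is good. So $a(x)=a(y)$ and $\tau(x)=\tau(y)$, and the same is true.

Thus $\widehat S$ is a surface. Outside $\Lambda$ we have $a=0$, so $\tau$ is constant on the connected set $\mathbb Z^k\setminus\Lambda$ and vanishes there. Hence $\widehat S\in\mathcal S_\Lambda$. The last assertions follow from the definition of $\widehat S$. ∎

A surface is *reduced* if it contains no nonempty finite surface. By (4), a finite surface has an even number of horizontal plaquettes over every site. So removing one from $S\in\mathcal S_\Lambda$ leaves us in $\mathcal S_\Lambda$ and improves $S$ for our order. After finitely many removals we reach a reduced surface.

The *shape* of a wall $W$ of a reduced surface is the surface obtained by erasing all the other walls. It determines $W$, $s(W)$ and $\tau_W$. The set $S[W]$ is obtained by translating the plaquettes of the shape over $W$ by $\sum_{W'\ne W}\tau_{W'}$, which is constant on $W$. In particular, $S$ is determined by the shapes of its walls.

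### 3.3. Counting walls

For Peierls contours, estimates of the following kind are due to Lebowitz and Mazel [12] and to Balister and Bollobás [1].

**Lemma 3.3.** *Let $W$ be a wall of a reduced surface. The graph $\Gamma$ on $S[W]$, in which plaquettes sharing a $(k-1)$-face are adjacent, is connected, and $s(W)\ge ck$. The number of shapes of size $s$ whose wall contains a given site is at most $e^{C\kappa s}$.*

*Proof. Step 1: connectivity.* Call a plaquette *plain* if it is the only horizontal plaquette of $S$ over some site. By (O) and (4), a plaquette of $S[W]$ can share a face with one of $S\setminus S[W]$ only if it is the plain plaquette over a site that has a good neighbour.

The argument giving (4) shows that the number of horizontal plaquettes of a component of $\Gamma$ over $x$ has the same parity for all $x\in W$. Fix a site of $W$ with a good neighbour, and consider a component not containing the plain plaquette over it. Its parity is even, so it contains no plain plaquette. It is then a finite surface, which is excluded.

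*Step 2: every ball of radius 3 in $\Gamma$ has at least $k/(2n)$ vertices.* We may assume $k\ge2n$. A plaquette that is not plain has a different neighbour in $\Gamma$ across each of its $2k$ faces. So we only need to consider a centre $q$, over a site $x$, such that all vertices within distance 2 of $q$ are plain.

In that case every path of length at most 2 in $W$ starting from $x$ lifts to a path in $\Gamma$ starting from $q$. It suffices to find $k-n$ different endpoints of such paths.

Since $x$ is bad, it lies in the shadow $Y$ of a non-horizontal plaquette $q'=\sigma\times\rho\in S$. Let $i$ be one of the directions along which $\sigma$ extends; there are at least $k-n$ of them. Take a plaquette $q''\ne q'$ of $S$ containing the upper face of $q'$ in direction $i$. Its shadow is $Y\cup(Y+e_i)$, or a half of this cube other than $Y$.

This shadow lies in $W$, and it contains a site $y+e_i$ with $y\in Y$ equal or adjacent to $x$. Different directions $i$ give different sites. This proves the claim. As $|\Gamma|\le(2^n+1)s(W)$, we also get $s(W)\ge ck$.

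*Step 3: encoding.* Consider a shape of size $s$. Translate it horizontally so that the lexicographically first site of its wall is $0$. The site $-e_1$ is then good and has height $0$, so $(0,0)\in\Gamma$.

Choose a maximal subset of $\Gamma$ containing $(0,0)$ whose points are at mutual distances at least 7. By Step 2, this net has at most $Cs/k$ points. Every vertex is within distance 6 of it, so it can be traversed from $(0,0)$ in $Cs/k$ jumps of length at most 13. A plaquette of the lattice shares a face with $2k(2n+1)$ others. Hence there are at most $k^{Cs/k}$ possible nets.

A plaquette fails to extend in at most $n$ of the directions $1,\dots,k$. So, for some $i\le k$, the set $T$ of plaquettes of the shape that do not extend in direction $i$ has at most $Cs/k$ elements. They belong to $\Gamma$, and thus to a set of at most $k^Cs/k$ plaquettes determined by the net. This leaves at most $e^{C\kappa s}$ choices for $(i,T)$.

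The pair $(i,T)$ determines the shape. Indeed, the symmetric difference of two candidates is a finite surface whose plaquettes all extend in direction $i$. If it contains $q$, it must contain $q+e_i$. So it is empty.

Finally, at most $|W|\le2^ns\le e^{C\kappa s}$ translates of the wall contain a given site. ∎

As in the last line, the bound $s\ge ck$ allows us to absorb polynomial factors in $s$ into $e^{C\kappa s}$.

Two sets of sites *touch* if they intersect or are adjacent. A *collection* is a finite set of shapes, each carrying one of two colours. It is *attached* to a set $A$ if each of its walls is joined to $A$ by a chain of touching walls of the collection.

**Lemma 3.4.** *At most $\exp(C\kappa s+|A|/k)$ collections of total size at most $s$ are attached to a finite set $A$.*

*Proof.* We use the usual tree induction of cluster expansions [11]. Give a coloured shape $w$, with wall $W$, the activity $z(w)=e^{-\theta\kappa s(W)}$. By Lemma 3.3, if $\theta=\theta(n)$ is large, then for every site $y$,
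$$
\sum_{w\text{ touching }y}z(w)e^{|W|/k}\le2(2k+1)\sum_{m\ge ck}e^{-\theta\kappa m/2}\le\frac1k .
$$
Let $Z_g(A)$ be the sum of $\prod z(w)$ over the collections attached to $A$ by chains of at most $g$ walls. Then $Z_0=1$, and choosing a breadth-first spanning forest gives
$$
Z_{g+1}(A)\le\prod_{w\text{ touching }A}\big(1+z(w)Z_g(W)\big).
$$
By induction, $Z_g(A)\le e^{|A|/k}$ for all $g$ and $A$. Each collection to be counted has total activity at least $e^{-\theta\kappa s}$. ∎

## 4. Choice of the walls to erase

This section is deterministic. Fix a site $x$ and reduced surfaces $S\in\mathcal S_\Lambda$ and $S'\in\mathcal S_{\Lambda'}$. Two surfaces are needed for the convergence statement. We proceed in three steps:

1. Collect the walls that influence $x$.
2. Approximate the sum of their height functions on a sequence of grids.
3. Enlarge the collection until few other walls meet the places where these approximations fail.

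### 4.1. The initial region

For a finite connected set $O$, let $\operatorname{fill}(O)$ be the complement of the infinite component of $\mathbb Z^k\setminus O$. This operation is increasing. A *cluster* is a component of the set of sites that are bad for $S$ or for $S'$. It *encloses* $x$ if its fill contains $x$.

If no cluster encloses $x$, put $N=0$. Otherwise, let $\ell$ be the largest cardinality of an enclosing cluster, and let $I=\{x,x+e_1,\dots,x+(\ell-1)e_1\}$. An enclosing cluster meets both half-lines $x\pm\mathbb Z_{\ge0}e_1$, so it meets $I$.

Let $K_0$ be the union of $I$ and of the clusters meeting $I$. Let $N=N(x;S,S')$ be the total size of the walls of $S$ in $K_0$ plus that of the walls of $S'$ in $K_0$. Then $\ell\le2^nN$ and $|K_0|\le2^{n+1}N$. Exchanging the surfaces if necessary, we assume that $S$ contributes at least $N/2$.

For any set $A$, write $s(A)$ for the total size of the walls of $S$ meeting $A$. A *region* is a finite connected set $K\ni x$ that contains every wall of $S$ which meets $K$ or whose fill contains $x$. Thus $K_0$ is a region. The *record* of $K$ consists of $K$ and the shapes of the walls of $S$ in $K$. Its *size* is $s(K)$.

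If a wall $W$ is not contained in a region $K$, then $K$ lies in the infinite component of $\mathbb Z^k\setminus W$, where $\tau_W=0$. Consequently,
$$
\text{the record of }K\text{ determines the plaquettes of }S\text{ with foot in }K. \tag{6}
$$

### 4.2. Coarse-graining

Let $R\ge2$ be an integer, which will be chosen in Lemma 5.2 as a function of $n$. The constants $c,C$ do not depend on $R$. Put $r_j=2^jR$, and let $J=J(s)$ be the least $j\ge1$ with $3sr_j^{1-k}<1$.

**Lemma 4.1.** *Let $K$ be a region of size $s\ge1$, and put $\tau=\sum_{W\subset K}\tau_W$. For $1\le j\le J$ one can choose, as functions of the record, a map $\tau_j:\mathbb Z^k\to\mathbb Z^n$ and a set $A_j\supset\{\tau_j\ne\tau\}$ such that*
$$
|A_j|\le3r_js,\qquad K\cup A_j\text{ is connected},\qquad\tau_J=0.
$$
*As the record ranges over those of size $s$ with $|K|\le2^{n+3}s$, the number of possible maps $\tau_j$ is at most $\exp(Ck^2sr_j^{1-k}\log r_j)$.*

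*Proof.* Write $r=r_j$ and take a uniformly random translate of the grid $r\mathbb Z^k$. Let $\pi(y)$ be the grid point with $y-\pi(y)\in[0,r)^k$, and put $\tau_j=\tau\circ\pi$. Join $\pi(y)$ to $y$ by adjusting the coordinates $1,\dots,k$ in turn. Let $A_j$ be the set of sites $y$ such that $\tau$ is not constant on this path.

The edges along which $\tau$ changes lie in $K$, and the part of a path after such an edge lies in $A_j$. So $K\cup A_j$ is connected.

An edge of direction $i$ can be used only if its coordinates $i+1,\dots,k$ are grid coordinates, which has probability $r^{i-k}$. It is then used by at most $r^{k-i+1}$ paths. By (5), the mean of $|A_j|$ is at most $rs$.

An edge lies on a grid line with probability $r^{1-k}$. So the $\ell^1$ variation of $\tau$ between neighbouring grid points has mean at most $sr^{1-k}$. By Markov's inequality, some translate makes both quantities at most three times these bounds, and we choose the first such translate. For $j=J$ the variation is zero, so $\tau_J=0$.

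Now let $j<J$ and $m=\lfloor3sr^{1-k}\rfloor\ge1$. At most $m$ grid segments carry a nonzero increment, and each of them meets $K$. Order them along a walk from $x$, of length at most $2|K|$, that visits all of $K$. Starting from $x$, the successive displacements between their lower endpoints have total $\ell^1$ norm at most $2|K|+2mr\le Cs$.

The $\ell^1$ ball of radius $L$ in $\mathbb Z^d$ has at most $(2e(1+L/d))^d$ points. Taking $d=km$ and using $s/m\le r^{k-1}$, we get at most $\exp(Ck^2m\log r)$ choices for the endpoints. The number of segments, their directions and their increments account for at most $(m+1)k^m(4e)^{nm}$ further choices. These data determine the finitely supported map $\tau_j$. ∎

### 4.3. Enlargement

Let $K^j$ be the union of $K$, $A_j$ and the walls of $S$ meeting $A_j$. It is again a region. Call $K$ *stable* if
$$
s(K^j)\le r_j\,s(K)\qquad\text{for }1\le j\le J(s(K)). \tag{7}
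$$

Start from $K_0$. As long as the current region $K$ is not stable, replace it by $K^j$ for the first $j$ violating (7). The size at least doubles at each step, and $S$ has finitely many walls. So the procedure ends with a stable region of size at least $N/2$.

Let $\mathcal R(s)$ be the set of all records of size $s$ that occur at some stage of this procedure, for our fixed $x$ and for some pair of surfaces. This set does not depend on the weights.

**Lemma 4.2.** *Every record in $\mathcal R(s)$ satisfies $|K|\le2^{n+3}s$, and $|\mathcal R(s)|\le e^{C\kappa s}$.*

*Proof.* The first bound holds for $K_0$. In a step from size $s_0$ to size $s$, we have $s_0\le s/2$ and $|A_j|\le3r_js_0\le3s$. So the new region has at most $(2^{n+2}+3+2^n)s\le2^{n+3}s$ sites.

An initial record of size $s$ is determined by $\ell\le2^{n+1}s$ and a collection attached to $I$ of total size at most $2s$. The colours distinguish the walls of $S$ from those of $S'$.

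Any other record is determined by the previous one, an index $j\le s$, and a collection attached to $A_j$ of total size at most $s$. By Lemma 3.4,
$$
|\mathcal R(s)|\le e^{C\kappa s}\max\Big(1,\max_{s_0\le s/2}|\mathcal R(s_0)|\Big).
$$
Induction gives $|\mathcal R(s)|\le e^{2C\kappa s}$. ∎

## 5. Energy estimates

From now on we assume (1) and (3), with $c_n\le1$ to be chosen. Call $S\in\mathcal S_\Lambda$ *almost optimal* if it is reduced and $H(S)\le\inf_{\mathcal S_\Lambda}H+1$.

**Proposition 5.1.** *If $c_n$ is small enough, there are $C_3,C_4>0$, depending only on $k$ and $n$, such that for all $\Lambda,\Lambda',x$ and $m\ge0$,*
$$
\mathbb P\big(N(x;S,S')\ge m\text{ for some almost optimal }S\in\mathcal S_\Lambda,\ S'\in\mathcal S_{\Lambda'}\big)\le C_3e^{-C_4m^\alpha}.
$$

For $\phi:\mathbb Z^k\to\mathbb Z^n$, let $H^\phi$ be the energy computed with the weights $t^\phi_q=t_{q+\phi(f(q))}$. This transformation permutes the weights of the plaquettes with any given foot, so it preserves their joint law.

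Fix $\Lambda$ and $x$. An *$s$-pair* is a reduced $S\in\mathcal S_\Lambda$ together with a stable region $K$ whose record is in $\mathcal R(s)$. For such a pair, let $\widehat S$ be obtained by erasing the walls in $K$, and let $\tau,\tau_j,A_j$ be as in Lemma 4.1.

We first show that shifting the weights by $\tau_1$ cannot bring the energy of $\widehat S$ far below the minimum.

**Lemma 5.2.** *If $R=R(n)$ is large enough, then with probability at least $1-2J(s)e^{-cs^\alpha/k}$, every $s$-pair satisfies*
$$
\inf_{\mathcal S_\Lambda}H\le H^{\tau_1}(\widehat S)+s/4 .
$$

*Proof.* If $J=1$, then $\tau_1=0$ and there is nothing to prove. For $1\le j<J$, let $B_j=\{\tau_j\ne\tau_{j+1}\}$. It is contained in $A_j\cup A_{j+1}$, so $|B_j|\le9r_js$.

For $1\le j\le J$, let $\mathcal S_j$ be the set of surfaces in $\mathcal S_\Lambda$ that have at most $12r_is$ plaquettes with foot in $B_i$, for every $i$ with $j\le i<J$. Then
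$$
\mathcal S_1\subset\dots\subset\mathcal S_J=\mathcal S_\Lambda,
$$
and $\mathcal S_j$ depends only on $s$ and $(\tau_j,\dots,\tau_J)$.

At most $|A|+s(A)$ plaquettes of $S$ have their foot in a set $A$, and erasing walls does not increase this number. By (7), $s(B_i)\le3r_is$. Hence $\widehat S\in\mathcal S_1$.

Put $\delta_j=(2^{-j/4}+2^{-(J-j)/4})/50$, so that $\sum_{1\le j<J}\delta_j<1/4$. Fix a possible value of $(\tau_j,\dots,\tau_J)$, and condition on the weights of the plaquettes with foot outside $B_j$. The infima of $H^{\tau_j}$ and $H^{\tau_{j+1}}$ over $\mathcal S_j$ then have the same law. It is of the form considered in Lemma 3.1, with $M=12r_js$. Since $1+v\le2k$, the inequality
$$
\inf_{\mathcal S_j}H^{\tau_{j+1}}\le\inf_{\mathcal S_j}H^{\tau_j}+\delta_js \tag{8}
$$
fails with probability at most $2\exp(-c\delta_j^2s/(kr_j))$.

By Lemmas 4.1 and 4.2, summing a geometric series, there are at most $\exp(Ck^2sr_j^{1-k}\log r_j)$ possible values of $(\tau_j,\dots,\tau_J)$. As $\delta_j^2\ge cr_j^{-1/2}$, the ratio of this exponent to the exponent in the failure probability is at most
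$$
Ck^3r_j^{5/2-k}\log r_j\le Cr_j^{-1/2}\log r_j .
$$
Here we used $k\ge3$ and $k^3\le3^k$. We choose $R$ so that the ratio is at most $1/2$.

The minimality of $J$ gives $r_J\le2(3s)^{1/(k-1)}$. Also, $\delta_j^2/r_j\ge c2^{(J-j)/2}/r_J$. So (8) holds for all $j$ and all possible values, except on an event of probability at most $2Je^{-cs^\alpha/k}$.

Off this event, $\inf_{\mathcal S_{j+1}}H^{\tau_{j+1}}\le\inf_{\mathcal S_j}H^{\tau_j}+\delta_js$. We sum over $j$ and use $\tau_J=0$ and $\widehat S\in\mathcal S_1$. ∎

The value of $R$ is now fixed. Next we show that erasing walls saves energy, even though individual weights may vanish.

**Lemma 5.3.** *If $c_n$ is small enough, then with probability at least $1-e^{-\kappa s}$, every $s$-pair satisfies*
$$
H^{\tau_1}(\widehat S)\le H(S)-s/2.
$$

*Proof.* Let $U$ be the union of $A_1$ and the walls in $K$. Considering only plaquettes whose shadow meets $\Lambda$, put
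$$
P=\{q\in S:f(q)\in U\},\qquad Q=\{q+\tau_1(f(q)):q\in\widehat S,\ f(q)\in U\}.
$$
Outside $U$ no wall is erased and $\tau_1=\tau$, so the shift of the weights exactly compensates that of the surface. Therefore
$$
H(S)-H^{\tau_1}(\widehat S)=t(P)-t(Q).
$$

By the definition of size, $|P|-|Q|=s$. By (7), $|P|\le|U|+s(K^1)\le CRs$. For fixed $(P,Q)$, the variable $t(P)-t(Q)-s$ is thus a sum of at most $CRs$ independent terms $\pm(t_q-1)$. Applying (1) with $\lambda=c/(Rv)\le1/v$ gives
$$
\mathbb P\big(t(P)-t(Q)<s/2\big)\le e^{-cs/(Rv)}\le e^{-c\kappa s/(Rc_n)} .
$$

By (6), the pair $(P,Q)$ is determined by the records of $K$ and $K^1$. The second record is determined by the first and a collection attached to $A_1$ of total size at most $r_1s$. By Lemmas 4.2 and 3.4, there are at most $e^{CR\kappa s}$ possible pairs $(P,Q)$. A union bound concludes when $c_n$ is a small enough multiple of $R^{-2}$. ∎

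*Proof of Proposition 5.1.* We may assume $m>8$. On the event considered, Section 4 gives an $s$-pair with $s\ge m/2>4$, for $\Lambda$ or for $\Lambda'$, whose surface $S$ is almost optimal. If the inequalities of Lemmas 5.2 and 5.3 both held, we would have
$$
\inf H\le H(S)-s/4<H(S)-1,
$$
which is impossible. So the probability is at most
$$
2\sum_{s\ge m/2}\big(e^{-\kappa s}+2J(s)e^{-cs^\alpha/k}\big).
$$
Since $J(s)\le C\log(2s)$, the result follows. ∎

## 6. Final proofs

### 6.1. Proof of Theorem 2.1

*Existence.* Every wall of a surface in $\mathcal S_\Lambda$ meets $\Lambda$. Apply Proposition 5.1 with $S=S'$ at each site of $\Lambda$. Almost surely, the walls of all almost optimal surfaces have bounded size. By Lemma 3.3 there are then finitely many almost optimal surfaces. Since reduction improves a surface, the best of them is $S_\Lambda$.

*Proof of 1.* Let $N=N(x;S_\Lambda,S_\Lambda)$. If $N=0$, the only plaquette over $x$ is $(x,0)$. Otherwise $\|a\|_1\le N$ on $K_0$, by (5) and because the walls outside $K_0$ do not contribute to $a$ there. This settles the case where $x$ is good.

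If $x$ belongs to a wall $W$, then $W\subset K_0$. The connected graph on $S_\Lambda[W]$ has at most $CN$ vertices, and it contains a plain plaquette $(y,a(y))$ with $y\in W$. So all plaquettes over $x$ are within distance $CN$ of $\Pi$. Proposition 5.1 gives the claim.

*Proof of 2.* Suppose that $S=S_\Lambda$ and $S'=S_{\Lambda'}$ differ over $x$. Then $x$ is bad or has nonzero height for one of them, so some cluster encloses $x$. Take an enclosing cluster $O$ for which $U=\operatorname{fill}(O)$ is maximal.

We claim that every site $y\notin U$ adjacent to $U$ is good and has height $0$ for both surfaces. Such a site is adjacent to $O$, so it is good for both. Suppose that one of its heights is nonzero. Then $y$ lies in a finite component of the complement of another cluster $O'$. This component contains the connected set $O\cup\{y\}$. Hence $\operatorname{fill}(O')\supset U\cup\{y\}$, which contradicts maximality.

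By the claim and (O), exchanging the plaquettes of $S$ and $S'$ over $U$ produces two surfaces $T$ and $T'$. If $U\subset\Lambda\cap\Lambda'$, then $T\in\mathcal S_\Lambda$ and $T'\in\mathcal S_{\Lambda'}$. As $T\ne S$, the surface $S$ is strictly preferred to $T$. But
$$
(S\setminus T,\,T\setminus S)=(T'\setminus S',\,S'\setminus T'),
$$
so $T'$ is strictly preferred to $S'$, which is impossible.

Thus $U$ is not contained in $x+[-L,L]^k$. Since $U$ lies in the smallest box containing $O$, we get $L\le|O|\le2^nN(x;S,S')$. Proposition 5.1 gives the claim.

*Proof of 3.* Convergence follows from 2 and the Borel–Cantelli lemma. The parity conditions pass to the limit. For a finite surface $Z$ and $\Lambda=[-L,L]^k$ with $L$ large, we have $S_\Lambda\triangle Z\in\mathcal S_\Lambda$. Hence $t(Z\cap S_\Lambda)\le t(Z\setminus S_\Lambda)$, and $S_\infty$ is minimal.

By 2 again, the boxes $u+[-L,L]^k$ give the same limit for every $u\in\mathbb Z^k$. Our order commutes with translations, so $S_\infty$ is covariant.

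For $z\in\mathbb Z^n$, apply the construction to the weights $(t_{q+z})$ and translate the result by $z$. This gives another covariant minimal surface for the original weights. By 1, the height $a(0)$ of $S_\infty$ is integrable. By the ergodic theorem, the spatial average of the height of the new surface is $z+\mathbb Ea(0)$. So these surfaces are pairwise distinct. ∎

### 6.2. Proof of the corollaries

*Proof of Corollary 2.2.* Dividing the couplings by their mean does not change the ground states. The normalized law satisfies (1) for some $v$ independent of $D$, so (3) holds with $n=1$ and $k=D-1$ when $D$ is large.

Each surface given by Theorem 2.1 crosses every vertical column a finite and odd number of times. Give a cube the spin $+1$ when the number of crossings below it is odd, and $-1$ otherwise. This configuration has the given surface as its interface, so it is a ground state of the required form. ∎

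*Proof of Corollary 2.3.* Take $t=1/p$ with probability $p$, and $t=0$ otherwise. For $|\lambda|\le p$,
$$
\log\mathbb Ee^{\lambda(t-1)}\le p\big(e^{\lambda/p}-1-\lambda/p\big)\le\lambda^2/p .
$$
So (1) holds with $v=1/p$, and (3) holds for $p\ge C\log D/D$.

Now fix $v=c_1k/\log k$, with $k=D-1$. For $p\ge1/2$ and $|\lambda|\le1/v$, we have $|t-1|\le1$, and therefore
$$
\mathbb Ee^{\lambda(t-1)}\le1+\lambda^2e^{1/v}(1-p)/p.
$$
This implies (1) when $p$ is close enough to $1$. ∎

*Proof of Corollary 2.4.* Place the gauge spins on the edges of the dual lattice, whose squares correspond to the $(D-2)$-cells. A square is frustrated when the product of its four spins is $-1$, and it then costs twice its coupling.

The frustrated squares form a surface. Conversely, every surface arises in this way, because every mod 2 cocycle of degree 2 on $\mathbb R^D$ is a coboundary. Flipping finitely many spins changes the surface by a finite surface. So a configuration associated with $S_\infty$ is a ground state, and it has infinitely many frustrated squares. ∎

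## 7. Perspectives

The assumption $k\ge3$ is essential in Lemma 5.2, where the entropy of a coarse-graining must be smaller than the concentration exponent. For $k\le2$ we do not expect localization for continuous weights, in view of the result of Bovier and Külske [5] for the solid-on-solid model. Theorem 2.1 says nothing about the existence of delocalized infinite minimal surfaces in those dimensions.

In Corollary 2.2 the dimension $D_0$ depends on the law, and arbitrary disorder in a fixed dimension remains open. The physics predictions reviewed in [2] suggest the following statement.

**Conjecture 7.1.** *There is a dimension $D_0$ such that, for all $D\ge D_0$ and every atomless coupling law with an exponential moment, the heights of the minimal cutset $S_\Lambda$ over a given site are tight as $\Lambda$ varies.*

Our argument uses (3) to ensure that erasing a large set of walls saves an energy proportional to its size. At strong disorder, walls should occupy a large part of the surface. A proof of the conjecture would then require a notion of wall at a coarser scale.
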